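\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{op}{Open Problem}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sP}{\mathsf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\bt}{\mathbf t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\hy}{\mathsf y}
\newcommand{\negl}{\mathsf{negl}}
\newcommand{\Var}{\operatorname{Var}}

\title{Linear speed of planar Ising interfaces in a weak magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

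\begin{abstract}
We consider the Glauber dynamics of the two-dimensional Ising model at any fixed temperature below the critical one, in a small field $h>0$. Linear response theory predicts that an interface between the two phases moves at a speed of order $h$. We prove this prediction, uniformly in the direction of the interface. The lower bound holds at all large times, and also applies to droplets of radius at least $C/h$. The upper bound holds up to any fixed power of $1/h$. The main step is a Hardy inequality of optimal order for the interface, which we obtain by moving a single kink along it through local resamplings.
\end{abstract}

\section{Introduction}

Below its critical temperature, the planar Ising model has two phases, which may coexist on either side of an interface. A field $h>0$ favours the plus phase and sets the interface in motion. For small $h$, the speed is expected to be proportional to $h$. The coefficient is called the \emph{mobility}, and it also governs motion by curvature. Spohn~\cite{Spo} proposed a Green--Kubo formula for it; see~\cite{RK} for approximations and simulations.

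The same speed enters the theory of metastability. The minus phase decays by nucleating droplets of radius of order $1/h$, which then grow. Schonmann and Shlosman~\cite{SS} made this picture rigorous at the exponential scale. They needed, and proved, that supercritical droplets grow at speed at least $e^{-o(1/h)}$. As far as we know, the true order of the speed has not been determined at any fixed positive temperature.

In this paper we show that the speed is of order exactly $h$, at every subcritical temperature and in every direction. We do not identify the constant of proportionality.

\subsection{The model and the main results}

Fix $\beta>\beta_c$. The spins $\sigma_x=\pm1$ live on the \emph{sites} of $\V=(\Z+\frac12)^2$, so that contours live on $\Z^2$. Let $\mu^\pm$ be the two pure phases at zero field, and $m^*=\mu^+[\sigma_x]>0$.

Each site has a Poisson clock of rate one, and each ring carries a uniform mark in $[0,1]$. At a ring of $x$, the spin becomes $+$ if the mark is smaller than
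\[
\Big(1+\exp\Big(-2\beta\sum_{y\sim x}\sigma_y-2h\Big)\Big)^{-1},
\]
and becomes $-$ otherwise. All processes use the same clocks and marks, which preserves the order of configurations. For $U\subset\R^2$, let $(\sigma^U_t)$ start from $+$ on $U$ and $-$ elsewhere. Let $(\sigma_t^\pm)$ start from the constant configurations.

\begin{Th}[Lower bound on the speed]\label{th:low}
Let $\beta>\beta_c$. There exist $c,C>0$ such that the following holds for every $K$ and every $0<h<h_0(\beta,K)$. If $U$ is a union of discs of radius $C/h$, if $t\ge h^{-4/3}\log(1/h)$ and if $d(x,U)\le cht$, then
\[
\PP[\sigma^U_t(x)\ne\sigma^+_t(x)]\le h^K.
\]
\end{Th}

\begin{Th}[Upper bound on the speed]\label{th:up}
Let $\beta>\beta_c$. There exists $C>0$ such that the following holds for every $K$ and every $0<h<h_0(\beta,K)$. If $U$ is convex, if $h^{-4/3}\log(1/h)\le t\le h^{-K}$ and if $d(x,U)\ge Cht$, then
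\[
\PP[\sigma^U_t(x)\ne\sigma^-_t(x)]\le h^K.
\]
\end{Th}

Both theorems apply to half-planes and to large discs. In the time range of Theorem~\ref{th:up}, one has $\EE[\sigma_t^\pm(x)]\to\pm m^*$ as $h\to0$, by~\cite{SS} and monotonicity. We deduce the following.

\begin{Cor}
Let $\beta>\beta_c$. There exist $c,C>0$ such that, for every $K$, as $h\to0$,
\[
\EE\big[\sigma_t^{\{y\,:\,y\cdot e\le0\}}(x)\big]\longrightarrow
\begin{cases}+m^*&\text{if }x\cdot e\le cht,\\-m^*&\text{if }x\cdot e\ge Cht,\end{cases}
\]
uniformly in $x$, in the unit vector $e$, and in $h^{-4/3}\log(1/h)\le t\le h^{-K}$.
\end{Cor}

\subsection{Related works}

Driven interfaces are better understood in limits where the model simplifies. These include zero temperature~\cite{Lac}, the regime $\beta\to\infty$ at fixed $h$~\cite{DS}, and the mean-field equation associated with Kac interactions~\cite{DGP}. At fixed temperature, the results of~\cite{SS} were complemented in~\cite{GMV} by an exponential law for the transition time in a box.

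The closest line of work concerns relaxation at zero field in a box of side $\ell$, with plus or Dobrushin boundary conditions. The expected time is $\ell^2$. After the successive bounds of~\cite{Mar,CGMS,MT,LMST}, Ganguly and Gheissari~\cite{GG} recently obtained a bound $\ell^{C_\beta}$, by combining weak Poincar\'e inequalities with Ornstein--Zernike theory. Heuristically, an interface of length $\ell$ advances by $h\ell^2$ in one relaxation time. A linear speed therefore calls for an estimate with the exponent $2$ and without any logarithmic loss. We do not use the main results of these papers.

We work slightly above the length scale $h^{-2/3}$, at which the field competes with the Gaussian fluctuations of the interface~\cite{IOSV}. Several of our tools have earlier origins. Resampling an interface between two of its points, and inserting steps into it, are used for equilibrium questions in~\cite{Ham,DP}. Lemma~\ref{lem:local} adapts the block argument of~\cite{Mar,CGMS}. The area serves as a slow variable in~\cite{BM}, and Lemma~\ref{lem:davies} follows Davies' method~\cite{Dav}. The motion of the kink is analogous to the moving particle lemma for exclusion processes~\cite{KL}. As in~\cite{GG}, our functional inequalities contain a small additive error.

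\subsection{A sliding strategy}

Consider an interface of length $N$ whose ends are free to slide. Raising it by one unit multiplies its weight by $e^a$, with $a\asymp hN$. If its mean height diffuses with a coefficient of order $1/N$, it should drift at speed $a/N\asymp h$.

The upper bound on this coefficient comes from the fact that only $O(N)$ spin flips affect the interface. For the lower bound, we raise the interface by inserting a vertical step at one end and carrying it to the other. The step must cross the irreducible pieces of the interface. A piece of size $r$ has probability $e^{-cr}$, while crossing it costs only $e^{Cr^{3/4}}$. The total cost is thus $O(N)$.

Finally, we use such interfaces, with their ends bent downwards or upwards, as barriers for the dynamics in the plane.

\subsection{Open problems}

\begin{op}
Prove that the speed divided by $h$ converges, and identify the limit with the formula of~\cite{Spo}.
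\end{op}

\begin{op}
Extend Theorem~\ref{th:up} to all times $t\le e^{c/h}$.
\end{op}

\subsection{Organisation of the paper}

Section~\ref{sec:pre} contains the equilibrium inputs and a local resampling inequality. Section~\ref{sec:slide} treats the sliding interface. The two theorems are proved in Section~\ref{sec:plane}. One lemma is proved in the appendix.

\paragraph{Notations and conventions.} The constants $c,C>0$ depend only on $\beta$ and may change from line to line. We write $B_r(x)=x+[-r,r]^2$, and $\DD(x,r)$ for the closed Euclidean disc. The configuration $\sigma^x$ is $\sigma$ flipped at $x$, and $\nabla_xf(\sigma)=f(\sigma^x)-f(\sigma)$. The zero-field Ising measure in $V$ with boundary condition $s$ is $\mu_V^s$. A quantity is $O(h^\infty)$ if it is $O(h^K)$ for every $K$.

\section{Preliminary results}\label{sec:pre}

\subsection{The plus phase}

We triangulate $\V$ by adding the diagonals $\{x,x+(1,1)\}$, which carry no interaction. \emph{Clusters} refer to this triangulation. For $A\subset\V$, let $\mu^A$ be the zero-field plus measure with the spins of $A$ fixed to $+$. By~\cite{CCS} and the FKG inequality,
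\begin{equation}\label{eq:decay}
\mu^A[x\text{ lies in a minus cluster of diameter at least }r]\le Ce^{-cr}.
\end{equation}
Samples of $\mu^A$ and $\mu^{A\cup B}$ can be coupled so that they differ only on the minus clusters of the first sample that meet $B$. To do so, reveal these clusters site by site in a monotone way, then use the Markov property. We call this the \emph{cluster coupling}. It implies that, for finite $F\subset\V$,
\begin{equation}\label{eq:ratio}
1\le\frac{\mu^{A\cup B}[\sigma\equiv+\text{ on }F]}{\mu^{A}[\sigma\equiv+\text{ on }F]}\le\exp\Big(C\sum_{x\in F}e^{-c\,d(x,B)}\Big).
\end{equation}
Indeed, both probabilities are products of one-site conditional probabilities. These are at least $1/2$, and the two factors at $x$ differ by at most $Ce^{-c\,d(x,B)}$.

\subsection{Contours and their weights}

Contours consist of the edges of $\Z^2$ that separate opposite spins. At a vertex of degree four, they are split so as not to cross the diagonal. A \emph{path} is a sequence of distinct consecutive edges obeying this rule. Let $\Delta(\gamma)$ be the set of endpoints of the edges of the triangulation crossed by $\gamma$. For a simply connected $\Lambda\subset\V$ and a path, or family of paths, $\gamma$, set
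\[
q_\Lambda(\gamma)=e^{-2\beta|\gamma|}\mu^{\Lambda^c}[\sigma\equiv+\text{ on }\Delta(\gamma)],\qquad q=q_\V\le q_\Lambda.
\]
Up to a bounded factor per path, these are the random-line weights of~\cite{PV}.

Under a Dobrushin boundary condition in $\Lambda$ there is one open contour, the \emph{interface}. Its law is proportional to $q_\Lambda$. Let $\mu_\gamma$ be the law of $\sigma$ given that the interface is $\gamma$, and let $s^\gamma$ be the configuration with $\gamma$ as its only contour. Under $\mu_\gamma$, the product $\sigma s^\gamma$ has law $\mu^{\Lambda^c\cup\Delta(\gamma)}$.

The surface tension $\tau$ is a norm with the symmetries of the lattice. Its unit circle is smooth and has positive curvature~\cite{CIV}. Given a slope $|b|\le2$, define
\[
\bt=\nabla\tau(1,b),\qquad\fs(x)=\tau(x)-\bt\cdot x,\qquad\hy(x)=x_2-bx_1.
\]
We call $\hy(x)$ the \emph{height} of $x$. Note that $\bt\cdot e_2\ge0$ when $b\ge0$. If $\vartheta(x)$ is the angle between $x$ and $(1,b)$, then
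\begin{equation}\label{eq:sur}
\fs(x)\asymp|x|\vartheta(x)^2\ge c\,\hy(x)^2/|x|.
\end{equation}

We import the following facts. Let $G(x)=(1+|x|)^{-1/2}e^{-\tau(x)}$.

\begin{Th}[\cite{PV,CIV}]\label{th:OZ}
There exist $C_0,c,C>0$ such that the following holds.
\begin{enumerate}
\item[(a)] $\sum_{\gamma:0\to x}q(\gamma)\asymp G(x)$.
\item[(b)] Let $\eta_0,\dots,\eta_k$ be paths or single vertices, and let $y_i$ be the vector from the end of $\eta_{i-1}$ to the start of $\eta_i$. The paths in $\Lambda$ that start with $\eta_0$, run through the $\eta_i$ in order and end with $\eta_k$ have total $q_\Lambda$-weight at most $C^kq_\Lambda(\eta_0\cup\dots\cup\eta_k)\prod_{i=1}^kG(y_i)$.
\item[(c)] Call a vertex $z$ of a path a $\kappa$-break point if $\bt\cdot(y-z)<0$ for all earlier vertices $y$, while all later vertices satisfy
\[
\bt\cdot(y-z)>0\quad\text{and}\quad|y-z|\le C_0+\kappa\,\bt\cdot(y-z).
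\]
Uniformly in $b$ and $x$, the paths from $0$ to $x$ with fewer than $c|x|$ $C_0$-break points have total $q$-weight at most $Ce^{-\bt\cdot x-c|x|}$.
\end{enumerate}
\end{Th}

Item (a) is the Ornstein--Zernike estimate for the dual two-point function. Item (b) is the usual consequence of Griffiths' inequality: the sum over one connecting arc, given the rest, is bounded by that two-point function. Item (c) is the mass gap estimate of~\cite[Section~2]{CIV}; see~\cite{GI,IOSV} for this theory in the language of Peierls contours. We may enlarge $C_0$ at will.

From now on, a \emph{break point} is a $2C_0$-break point. Break points cut a path into \emph{pieces}. A piece between two break points, with displacement $X$, has diameter at most $C|X|$. Suppose that a piece ends at $z'$ and has an interior $C_0$-break point $z$ of its own. If $\bt\cdot(z'-z)\ge1$, the triangle inequality makes $z$ a break point of the whole path, which is impossible. Hence $|z-z'|\le2C_0$, and there are boundedly many such $z$. By (a) and (c),
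\begin{equation}\label{eq:gap}
\sum_{\text{pieces }\omega:0\to X}q(\omega)\le Ce^{-\bt\cdot X-c|X|}.
\end{equation}
Moreover, if the families $\eta$ and $\eta'$ lie respectively before and after a break point, then \eqref{eq:ratio} gives
\begin{equation}\label{eq:split}
q_\Lambda(\eta\cup\eta')\asymp q_\Lambda(\eta)q_\Lambda(\eta').
\end{equation}

\begin{Lemma}\label{lem:tube}
Let $v,v'\in\Z^2$, with $v'_1-v_1=R$ large and $|\hy(v'-v)|\le5$. Consider the paths from $v$ to $v'$ that stay strictly between the vertical lines through their endpoints, and within distance $C\sqrt{R\log R}$ of $[v,v']$. Their total $q$-weight is at least $R^{-C}e^{-\tau(v'-v)}$.

If $\Lambda$ contains these paths, the interface from $v$ to $v'$ in $\Lambda$ visits $y$ and then $y'$ with probability at most
\begin{equation}\label{eq:visit}
R^C\exp\big(-\fs(y-v)-\fs(y'-y)-\fs(v'-y')\big).
\end{equation}
\end{Lemma}

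\begin{proof}
By (a) and (b), half of the weight from $v$ to $v'$ comes from paths whose vertices $z$ all satisfy $\fs(z-v)+\fs(v'-z)\le C\log R$. Such a path contains a subpath that joins the lines $x_1=v_1+2$ and $x_1=v_1'-2$ and stays strictly between them. By \eqref{eq:sur}, the subpath is as close to $[v,v']$ as required, and its ends are within $C\log R$ of $v$ and $v'$. By (b), these subpaths have total weight at least $R^{-C}e^{-\tau(v'-v)}$. We connect them to $v$ and $v'$ along the lines $x_1=v_1+1$ and $x_1=v_1'-1$, which costs a factor $R^{-C}$. The second claim follows from the first and (b).
\end{proof}

\subsection{A local resampling inequality}

A site is a \emph{defect} of a configuration $s$ if it has a nearest neighbour of the opposite sign. The next lemma is proved in the appendix. No regularity of $V$ is assumed.

\begin{Lemma}\label{lem:local}
Let $V$ be contained in a box of radius $R\ge1$. Assume that the defects of $s$ in $V$ all lie within distance $3$ of some line. Then, for every $f$,
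\[
\Var_{\mu_V^s}(f)\le e^{CR^{3/4}}\sum_{x\in V}\mu_V^s[(\nabla_xf)^2].
\]
\end{Lemma}

\begin{Prop}\label{prop:res}
Let $\pi=\mu^s_{A^c}$, where $A^c$ is contained in a vertical strip, and let $r\ge1$ and $u\in\R^2$. Assume that the defects of $s$ outside $A$ lie in $B_r(u)$ and within distance $3$ of some line. Let $E_\alpha=\{\sigma=s_\alpha\text{ on }A_\alpha\}$ be disjoint events such that
\[
A\subset A_\alpha\subset A\cup B_r(u),\qquad s_\alpha=s\text{ on }A\cup B_r(u)^c,
\]
and such that $s_\alpha$ has no defect outside $A_\alpha$. Write $\pi_\alpha=\pi[\,\cdot\mid E_\alpha]$ and $\bar\pi=\pi[\,\cdot\mid\bigcup E_\alpha]$. Then, for every local function $f$,
\[
\sum_\alpha\pi[E_\alpha]\big(\pi_\alpha[f]-\bar\pi[f]\big)^2\le e^{Cr^{3/4}}\sum_x\frac{\pi[(\nabla_xf)^2]}{(1+|x-u|)^3}.
\]
\end{Prop}

\begin{proof}
Denote the left-hand side by $\|f\|_*^2$ and the sum on the right by $\mathcal D$. Then $\|\cdot\|_*$ is a seminorm, and $\|f\|_*^2\le\pi[f^2]$.

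Call a site \emph{wrong} if $\sigma_x\ne s_x$. For $i\ge0$, let $R_i=2^{i+2}r$, and let $K_i$ be the union of the clusters of wrong sites that meet $B_{R_i}(u)^c$. Note that $K_i$ determines $K_{i+1}$. Set $f_i=\pi[f\mid K_i]$ and $f_{-1}=f$.

Let $V_i$ be the set of sites of $B_{R_i}(u)\setminus A$ that are neither in $K_i$ nor adjacent to it in the triangulation. Given $K_i$, the configuration is known outside $V_i$ and has law $\mu^s_{V_i}$ inside. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:incr}
\pi[(f_{i-1}-f_i)^2]\le\pi[(f-f_i)^2]\le e^{CR_i^{3/4}}\mathcal D.
\end{equation}

Under $\pi_\alpha$, the product $\sigma s_\alpha$ has law $\mu^{A_\alpha}$. Use the cluster coupling with $\mu^{A\cup B_r(u)}$. Unless a minus cluster of $\sigma s_\alpha$ joins $B_{r+1}(u)$ to $B_{R_i}(u)^c$, the set $K_i$ is the union of the minus clusters of the second sample that meet $B_{R_i}(u)^c$. The law of the second sample does not depend on $\alpha$. By \eqref{eq:decay}, the laws of $K_i$ under $\pi_\alpha$ and $\bar\pi$ are therefore within $Ce^{-cR_i}$ in total variation. If $\phi$ is a function of $K_i$, the Cauchy--Schwarz inequality gives
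\[
(\pi_\alpha[\phi]-\bar\pi[\phi])^2\le Ce^{-cR_i}(\pi_\alpha[\phi^2]+\bar\pi[\phi^2]),
\]
and so $\|\phi\|_*^2\le Ce^{-cR_i}\pi[\phi^2]$. In particular $\|f_i\|_*\to0$. Using \eqref{eq:incr},
\[
\|f\|_*\le\sum_{i\ge0}\|f_{i-1}-f_i\|_*\le\Big(e^{CR_0^{3/4}}+C\sum_{i\ge1}e^{-cR_{i-1}+CR_i^{3/4}}\Big)\sqrt{\mathcal D}.\qedhere
\]
\end{proof}

\subsection{Scales and local coalescence}\label{sec:scales}

Let $n$ be a large integer, to be chosen in terms of $\beta$. The constants $c,C$ do not depend on $n$ until it is fixed in Section~\ref{sec:plane}. The field $h$ is always small in terms of $n$. With $\mathsf L=\log(1/h)$, set
\[
\ell=\lceil h^{-2/3}\mathsf L^{3/8}\rceil,\quad T=\ell^2,\quad D=hT,\quad N=n^{10}\ell,\quad\rho=N^{1/4},\quad r_*=\mathsf L^{6/5}.
\]
We shall show that an interface advances by order $D$ in time $T$. The relevant free energy is
\begin{equation}\label{eq:H}
H=h^2NT=hND=ND^2/T=n^{10}D^2/\ell\sim n^{10}\mathsf L^{9/8}.
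\end{equation}
Thus $\log N\ll H\ll r_*$ and $\rho\ll\sqrt{N\log N}\ll D=N^{1/2+o(1)}$. A quantity is \emph{negligible}, and written $\negl$, if it is at most $e^{-cr_*}$. It remains negligible after multiplication by $e^{O(H)}$. We also let $\varphi(r)=\exp(r^{4/5})$, so that $\varphi(Cr_*)=N^{o(1)}$.

Let $J=\lceil TN^{-1/5}\rceil$, and cut time into \emph{steps} of duration $T/J$. We write $\sigma_{[j]}=\sigma_{jT/J}$. Let $\Phi_j$ be the random increasing map that performs step $j$, and let $\zeta_j^\pm$ be the images of the constant configurations under $\Phi_j$.

A site $x$ is \emph{screened} in step $j$ if no chronological chain of rings at neighbouring sites leads from the boundary of $B_\rho(x)$ to $x$ during this step. This fails with probability at most $e^{-c\rho}$. When it holds, the evolution at $x$ during the step depends only on the data in $B_\rho(x)$.

Every process satisfies $\zeta_j^-\le\sigma_{[j]}\le\zeta_j^+$. We say that $\sigma$ is \emph{$\pm$-saturated} at $(x,j)$ if $\sigma_{[j]}(x)=\zeta_j^\pm(x)$. For two processes $\sigma$ and $\xi$,
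\begin{equation}\label{eq:order}
\sigma\text{ is $+$-saturated or }\xi\text{ is $-$-saturated at }(x,j)\quad\Longrightarrow\quad\sigma_{[j]}(x)\ge\xi_{[j]}(x).
\end{equation}

Given a configuration $\eta$, let $\eta'$ equal $\eta$ on $B_\rho(x)$ and $\mp$ elsewhere, and set $p_x^\pm(\eta)=\PP[\Phi_1(\eta')(x)\ne\zeta_1^\pm(x)]$.

\begin{Lemma}\label{lem:sat}
The quantities $\mu^\pm[p_x^\pm]$ and $\PP[\Phi_2(\zeta_1^\pm)(x)\ne\zeta_2^\pm(x)]$ are negligible.
\end{Lemma}

\begin{proof}
First run the dynamics at zero field, where the two signs play symmetric roles. If $\eta\sim\mu^+$, then
\[
m^*=\EE[\Phi_1(\eta)(x)]\le\EE[\Phi_2(\zeta_1^+)(x)]\le\EE[\zeta_1^+(x)].
\]
The last term only increases if we freeze plus spins outside $B_{r_*}(x)$. By Lemma~\ref{lem:local}, the dynamics in this box has relaxation time $N^{o(1)}$, whereas a step lasts about $N^{1/5}$. Together with \eqref{eq:ratio}, this shows that the last term is at most $m^*+\negl$. The claims at zero field follow by monotonicity and screening.

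The effect of a ring depends only on which of six intervals contains its mark. The field changes the lengths of these intervals by factors $1+O(h)$. Up to a negligible event, the two events of interest are determined by the rings in $B_{2\rho}(x)$ during two steps, and there are at most $N$ such rings. Since $hN\to0$, the field changes their probabilities by a bounded factor, up to a negligible error.
\end{proof}

Fix $c_0>0$ such that $\mu^\pm[p_x^\pm]\le e^{-2c_0r_*}$. We call $x$ \emph{$\pm$-stable} in $\eta$ if $p_x^\pm(\eta)\le e^{-c_0r_*}$. Being $+$-stable is an increasing property of $\eta$ in $B_\rho(x)$, and being $-$-stable is a decreasing one. A stable site is saturated at the next step, up to a negligible event.

\section{Analysis of a sliding interface}\label{sec:slide}

Fix $b\in[0,1]$ and consider the strip $S=\{x\in\V:|x_1|<3N\}$. For $k\in\Z$, let $\sP_k$ be the zero-field measure in $S$ with boundary condition $+$ where $\hy<k$ and $-$ elsewhere. Let $\sP_k'$ be obtained by raising the right endpoint of the interface by one unit. This changes a single spin adjacent to $S$, so $\sP'_k\le C\sP_k$ on the spins of $S$. Define
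\[
\Sigma^\circ=\{x\in\V:|x_1|,|\hy(x)|\le N\},\qquad\Sigma=\{x\in\V:|x_1|,|\hy(x)|\le N+3\rho\},
\]
and let $M=\sum_{x\in\Sigma}\sigma_x$. On $\{\pm1\}^\Sigma$, we consider the marginals
\[
\nu_0=\sum_{|k|\le N^{2/3}}\sP_k,\qquad\nu=e^{hM}\nu_0.
\]
These measures are not normalised.

Let $(\xi_t)$ be the heat-bath dynamics of $\nu$, driven by our clocks and marks. At a site whose neighbours all lie in $\Sigma$, it follows the Ising rule with field $h$. In particular, \eqref{eq:order} applies to $\xi$ at the screened sites of $\Sigma^\circ$. Its flip rates $c_x$ lie in $[c,1]$, and its Dirichlet form is $\cE(f,g)=\frac12\sum_x\nu[c_x\nabla_xf\,\nabla_xg]$.

We start $\xi$ near one of the two profiles $\pm\chi$, where
\[
\chi(x_1)=n^6D\,\min\Big\{1,\frac{(|x_1|-N+n^3\ell)_+}{n^3\ell}\Big\}.
\]
This profile vanishes except near the ends of $[-N,N]$ and beyond them. The goal of this section is the following result.

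\begin{Prop}\label{prop:bar}
There exist $c_1\in(0,1)$ and $C_1>0$, depending only on $\beta$, such that the following holds for $n$ large. For each $\phi\in\{\chi,-\chi\}$, there are an initial law for $\xi$ and at most $Cn^{21}$ deterministic \emph{test sites}, satisfying $|x_1|\le N-\rho$ and $|\hy(x)-c_1D|\le1$, such that with probability at least $1-e^{-cH}$:
\begin{enumerate}
\item[(i)] for $0\le j\le J$, every $x\in\Sigma^\circ$ with $\pm(\phi(x_1)-\hy(x))\ge C_1n^5D$ is $\pm$-stable in $\xi_{[j]}$;
\item[(ii)] for $j=0$, the same holds with $2D/n$ in place of $C_1n^5D$;
\item[(iii)] at least one test site is $+$-stable in $\xi_T$.
\end{enumerate}
\end{Prop}

\subsection{Typical configurations at zero field}

For $x\in\Sigma^\circ$, let $\bar\sigma_x$ be $\sigma_x$ with its sign changed once for each closed contour of diameter at most $r_*$ surrounding $x$. This is a function of the spins in $\Sigma$. For an interval $I\subset[-N,N]$ with integer endpoints, define the \emph{mean height}
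\[
Y_I=\frac1{2|I|}\sum_{x\in\Sigma^\circ,\ x_1\in I}\bar\sigma_x.
\]
We set $Y=Y_{[-N,N]}$ and $a=4m^*hN$. The quantity $Y(\gamma)$ is defined in the same way, with $s^\gamma$ in place of $\bar\sigma$.

\begin{Def}
Let $|k|\le N^{2/3}$. An interface $\gamma$ of $\sP_k$ or $\sP_k'$ is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $|\hy-k|\le N^{3/5}$ along $\gamma$;
\item[(R2)] it has consecutive break points $z_0,\dots,z_p$, with $z_0$ and $z_p$ within $r_*$ of the lines $x_1=-3N/2$ and $x_1=3N/2$, whose increments $X_i=z_i-z_{i-1}$ satisfy $|X_i|\le r_*$;
\item[(R3)] $\sum_{i:z_i\in I\times\R}\varphi(|X_i|)\le C\ell$ for every interval $I$ of length $\ell$.
\end{enumerate}
A configuration is \emph{typical} if its interface $\gamma$ is regular and:
\begin{enumerate}
\item[(T1)] $\bar\sigma=s^\gamma$ on $\Sigma^\circ$;
\item[(T2)] $|hM-aY|\le1$;
\item[(T3)] every $x\in\Sigma^\circ$ with $d(x,\gamma)>2\rho$ is stable, with the sign $s^\gamma_x$.
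\end{enumerate}
\end{Def}

We have $\bt\cdot x=\tau(1,b)x_1+(\bt\cdot e_2)\hy(x)$. It follows that the parts of a regular interface before $z_0$ and after $z_p$ stay at distance at least $N/3$ from $\Sigma$.

\begin{Lemma}\label{lem:typ}
Under $\sP_k$ and $\sP_k'$, the interface is regular up to a negligible event. For every regular $\gamma$, a sample of $\mu_\gamma$ is typical up to a negligible event. Moreover, for $f:\{\pm1\}^\Sigma\to[0,1]$,
\begin{equation}\label{eq:bulk}
\Var_{\mu_\gamma}(f)\le N\sum_x\mu_\gamma[(\nabla_xf)^2]+\negl.
\end{equation}
\end{Lemma}

\begin{proof}
\emph{The interface.} By \eqref{eq:sur} and \eqref{eq:visit}, we may assume that (R1) holds and that $\gamma$ never backtracks horizontally by more than $N^{3/5}$. The \emph{central part} of $\gamma$ runs from its last visit to $x_1=-2N$ to its next visit to $x_1=2N$. In the region $|x_1|\le7N/4$, the break points of $\gamma$ and of its central part coincide, since $C_0$ is large. By \eqref{eq:ratio}, a possible central part $\eta$ satisfies $q_S(\eta)\le2q(\eta)$. Theorem~\ref{th:OZ}(b) and Lemma~\ref{lem:tube} then bound its probability by $N^Cq(\eta)e^{\bt\cdot X(\eta)}$, where $X(\eta)$ is its displacement. Property (R2) now follows from (b) and \eqref{eq:gap}.

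For (R3), put $\lambda=1/\varphi(r_*)$. The relevant pieces lie in a slab in which $\bt\cdot x$ varies by at most $C\ell$. Let $Z$ be the sum of $\varphi(|X|)$ over the pieces in this slab with displacement $|X|\le r_*$. Then $e^{\lambda Z}\le\prod(1+2\lambda\varphi(|X|))$. Expand this product. A term with $j\ge1$ pieces has $j-1$ gaps $y_i$ between them, which satisfy $\bt\cdot y_i\ge0$ and $\sum\bt\cdot y_i\le C\ell$. For $0<\lambda'\le1$, \eqref{eq:sur} gives
\[
\sum_{y:\,\bt\cdot y\ge0}G(y)e^{(1-\lambda')\bt\cdot y}\le C/\lambda'.
\]
Using (b), \eqref{eq:split} and \eqref{eq:gap}, we bound the expectation of $e^{\lambda Z}$ on the event under consideration by
\[
1+N^Ce^{C\lambda'\ell}\sum_{j\ge1}(C\lambda)^j(C/\lambda')^{j-1}.
\]
If $\lambda'$ is a large multiple of $\lambda$, this is at most $N^Ce^{C\lambda\ell}$. Since $\lambda\ell=N^{1-o(1)}$, Markov's inequality gives (R3).

\emph{The other spins.} Property (T1) follows from \eqref{eq:decay}. Below $\gamma$, the measure $\mu_\gamma$ dominates $\mu^+$, and above $\gamma$ it is dominated by $\mu^-$. Hence (T3) follows from the choice of $c_0$ and Markov's inequality.

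Go through the sites $x\in\Sigma$ one at a time. Reveal the spin at $x$ and, if $\sigma_x\ne s_x^\gamma$, the whole minus cluster of $\sigma s^\gamma$ at $x$ together with its outer boundary. At each stage, the unrevealed part of $\sigma s^\gamma$ has plus boundary conditions. Consequently, the newly revealed set lies in $B_{r_*}(x)$, up to a negligible conditional probability.

Proposition~\ref{prop:res} applies to these outcomes, with $u=x$ and $r=r_*$. Here $s$ is $s^\gamma$ flipped on the previously revealed clusters, and it has no unrevealed defect. The corresponding increment of the Doob martingale of $f$ thus has second moment at most
\[
N^{o(1)}\sum_y(1+|y-x|)^{-3}\mu_\gamma[(\nabla_yf)^2]+\negl.
\]
Summing over $x$ gives \eqref{eq:bulk}.

By the cluster coupling, the conditional means of $M$ for any two of these outcomes differ by at most $Cr_*^2$. We truncate the martingale increments of $M$ accordingly, which changes their means by a negligible amount. Azuma's inequality then gives $|M-\mu_\gamma[M]|\le N^{5/4}$, up to a negligible event. Also $|\mu_\gamma[\sigma_x]-m^*s_x^\gamma|\le Ce^{-c\,d(x,\gamma\cup S^c)}$, so that $\mu_\gamma[M]=4m^*NY(\gamma)+O(N^{5/4})$. As $hN^{5/4}\to0$, we obtain (T2).
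\end{proof}

\subsection{Upper bound on the displacement}

Let $C_*$ be a large constant, chosen in Section~\ref{sec:barproof}. A function $f:\{\pm1\}^\Sigma\to[0,1]$ is \emph{admissible} if it vanishes when $hM>C_*H$. The constants $C$ in the next two statements do not depend on $C_*$.

\begin{Lemma}\label{lem:davies}
Let $|I|\ge\ell$ and $\lambda\le1$. Let $\psi$ be a $\lambda$-Lipschitz function of $Y_I$, with $0\le\psi\le O(H)$. For every admissible $f$,
\[
-\cE(f,fe^{2\psi})\le\frac{C\lambda^2}{|I|}\,\nu[f^2e^{2\psi}]+\negl.
\]
\end{Lemma}

\begin{proof}
Put $\tilde f=fe^\psi$. A direct computation gives
\[
-\nabla_xf\,\nabla_x(fe^{2\psi})=4\tilde f(\sigma)\tilde f(\sigma^x)\sinh^2(\nabla_x\psi/2)-(\nabla_x\tilde f)^2.
\]
We drop the last term and integrate against $e^{hM}\sP_k$. Up to a negligible error, we may assume that $\sigma$ and $\sigma^x$ are both typical.

Suppose that $d(x_1,I)\le\ell$ and that the interface of $\sigma$ touches the unit square centred at $x$. Let $d_x$ be the diameter of its portion between the first and last visits to this square, and set $r_x(\sigma)=(1+d_x)^2$. In all other cases set $r_x(\sigma)=0$. Flipping $x$ modifies only this portion of the interface, so
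\[
|\nabla_xY_I|\le C|I|^{-1}r_x(\sigma)r_x(\sigma^x).
\]
By the definition of break points, $d_x\le C\max|X_i|$, where the maximum is over the pieces touching the square. Hence $|\nabla_x\psi|\le1$. Since a piece touches at most $C|X_i|^2$ squares, (R3) also gives $\sum_xr_x(\sigma)^4\le C|I|$. Therefore
\[
-\nabla_xf\,\nabla_x(fe^{2\psi})\le C\lambda^2|I|^{-2}\big((\tilde f^2r_x^4)(\sigma)+(\tilde f^2r_x^4)(\sigma^x)\big).
\]
The weights of $\sigma$ and $\sigma^x$ are comparable. Summing over $x$ and $k$ concludes the proof.
\end{proof}

\subsection{Lower bound on the displacement}

\begin{Prop}[Hardy inequality]\label{prop:hardy}
For every admissible $f$,
\[
\nu[f^2]\le\frac C{h^2N}\,\cE(f,f)+\negl.
\]
\end{Prop}

Set $W(\gamma)=e^{aY(\gamma)}$. Let $\Gamma_k$ be the set of regular interfaces of $\sP_k$ with $W(\gamma)\le e^{C_*H+2}$. The proposition rests on the following estimate for a translation by one unit.

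\begin{Lemma}\label{lem:kink}
For every admissible $f$ and every $|k|\le N^{2/3}$,
\[
\sum_{\gamma\in\Gamma_k}\sP_k[\gamma]\,W(\gamma)\big(\mu_{\gamma+e_2}[f]-\mu_\gamma[f]\big)^2\le CN\sum_x\sP_k[e^{hM}(\nabla_xf)^2]+\negl.
\]
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{prop:hardy}]
By Lemma~\ref{lem:typ}, and in particular (T2),
\[
\nu[f^2]\le C\sum_k\sum_{\gamma\in\Gamma_k}\sP_k[\gamma]\,W(\gamma)\big(\Var_{\mu_\gamma}(f)+\mu_\gamma[f]^2\big)+\negl.
\]
By \eqref{eq:bulk} and (T2), the variances contribute at most $CN\cE(f,f)+\negl$. This is acceptable, since $N\le1/(h^2N)$.

Fix a regular interface $\gamma$ of $\sP_0$, and let $F_k=\mu_{\gamma+ke_2}[f]$. We have $\sP_k[\gamma+ke_2]=\sP_0[\gamma]$ and $W(\gamma+ke_2)=e^{ak}W(\gamma)$. Let $k_1$ be the first $k$ for which $\gamma+ke_2\notin\Gamma_k$. By (R1), $|k_1|\le2N^{3/5}$. By (T2) and admissibility, $F_{k_1}$ is negligible. For $-N^{2/3}\le k<k_1$,
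\[
e^{ak/2}|F_k-F_{k_1}|\le\sum_{k\le j<k_1}e^{-a(j-k)/2}\,e^{aj/2}|F_{j+1}-F_j|.
\]
Young's convolution inequality yields
\[
\sum_{k<k_1}e^{ak}(F_k-F_{k_1})^2\le Ca^{-2}\sum_{k<k_1}e^{ak}(F_{k+1}-F_k)^2.
\]
Multiply by $\sP_0[\gamma]W(\gamma)$, sum over $\gamma$, and apply Lemma~\ref{lem:kink}. The result follows because $a^{-2}N\asymp1/(h^2N)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kink}]
\emph{Step 1: inserting the kink.} Let $\gamma\in\Gamma_k$ and $0\le i\le p$. The path $\gamma^i$ follows $\gamma$ up to $z_i$, takes the edge $[z_i,z_i+e_2]$, and then follows the rest of $\gamma$ translated by $e_2$. Since $z_i$ is a break point and $\bt\cdot e_2\ge0$, the two parts have no vertex in common. Thus $\gamma^i$ is an interface of $\sP_k'$. The weights $q_S$ are invariant under vertical translations, and the normalisations of $\sP_k$ and $\sP_k'$ are comparable. By \eqref{eq:split} and FKG,
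\begin{equation}\label{eq:kinkweight}
\sP_k[\gamma]\le C\sP_k'[\gamma^i].
\end{equation}

The interfaces $\gamma^p$ and $\gamma$ coincide within distance $N/4$ of $\Sigma$, and so do $\gamma^0$ and $\gamma+e_2$. By the cluster coupling, the corresponding means of $f$ differ by a negligible amount. Put $\delta_i=\mu_{\gamma^{i-1}}[f]-\mu_{\gamma^i}[f]$. Property (R3) gives $\sum_i\varphi(|X_i|)\le CN$, so the Cauchy--Schwarz inequality implies
\begin{equation}\label{eq:CS}
\big(\mu_{\gamma+e_2}[f]-\mu_\gamma[f]\big)^2\le CN\sum_{i=1}^p\frac{\delta_i^2}{\varphi(|X_i|)}+\negl.
\end{equation}

\emph{Step 2: crossing one piece.} The paths $\gamma^{i-1}$ and $\gamma^i$ agree up to $u=z_{i-1}$, and again from $v=z_i+e_2$ on. We call the pair $\kappa$ of these two common parts the \emph{frame} of $(\gamma,i)$. Let $E_\kappa$ be the event that the interface of $\sP'_k$ begins and ends with these two parts. It fixes the spins on $A=S^c\cup\Delta(\kappa)$.

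Apart from $u$ and $v$, the frame lies outside the slab $\{\bt\cdot u\le\bt\cdot x\le\bt\cdot v\}$. It therefore forms, together with the segment $[u,v]$, a curve without self-crossings. Define $s$ to take the fixed values on $A$, and elsewhere to be $+$ below this curve and $-$ on or above it. The defects of $s$ outside $A$ are within distance $3$ of $[u,v]$.

Apply Proposition~\ref{prop:res} to $\pi=\sP_k'[\,\cdot\mid E_\kappa]$, with $r=C(1+|v-u|)$. The events $E_\alpha$ are given by the possible completions of $\kappa$ inside $B_{r-1}(u)$. For a given frame, $\gamma$ is determined by $\gamma^{i-1}$, and also by $\gamma^i$. Using \eqref{eq:kinkweight}, we find
\begin{equation}\label{eq:frame}
\sum_{(\gamma,i)\text{ with frame }\kappa}\sP_k[\gamma]\,\delta_i^2\le Ce^{C|v-u|^{3/4}}\sum_x\frac{\sP'_k[\mathbf 1_{E_\kappa}(\nabla_xf)^2]}{(1+|x-u|)^3}.
\end{equation}

\emph{Step 3: summing over the frames.} Let $W_\kappa$ be the largest value of $W(\gamma)$ on the left of \eqref{eq:frame}. Let $\sigma\in E_\kappa$ be typical. Its interface is regular and $|v-u|\le r_*+1$. Hence the portion between $u$ and $v$ either has diameter at most $Cr_*$ or stays far from $\Sigma$. It follows that $|Y(\sigma)-Y(\gamma)|\le Cr_*$ for every $\gamma$ in \eqref{eq:frame}. Since $ar_*\to0$, (T2) gives $W_\kappa\le Ce^{hM(\sigma)}$.

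For fixed $u$ and $v$, the events $E_\kappa$ are disjoint, and $W_\kappa\le e^{O(H)}$. Therefore
\[
\sum_{\kappa\text{ with ends }u,v}W_\kappa\,\sP_k'[\mathbf 1_{E_\kappa}(\nabla_xf)^2]\le C\,\sP_k[e^{hM}(\nabla_xf)^2]+\negl.
\]
We combine this with \eqref{eq:CS} and \eqref{eq:frame}. It remains to observe that, for each $x\in\Sigma$,
\[
\sum_{u,v\in\Z^2}\frac{e^{C|v-u|^{3/4}}}{\varphi(|v-u-e_2|)\,(1+|x-u|)^3}\le C.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bar}}\label{sec:barproof}

\emph{The initial law.} Let $k$ be an integer nearest to $\phi(3N)$. The graph $\{\hy=\phi\}$ consists of five segments. Apply Lemma~\ref{lem:tube} to each of them, and concatenate the paths using FKG. By \eqref{eq:sur} and \eqref{eq:H}, the $\sP_k$-probability that $|\hy-\phi|\le D/n$ along the interface is at least
\[
N^{-C}\exp\Big(-C\frac{(n^6D)^2}{n^3\ell}\Big)\ge e^{-CH/n}.
\]
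We start $\xi$ from $\sP_k$ conditioned on this event and on being typical. Property (ii) then follows from (T3). Initially we have $|Y|\le2D/n$, and hence $|hM|\le CH/n$.

Let $\mathfrak T$ be the first time at which $hM>C_*H$. Let $f_t$ be the density of $\PP[\xi_t\in\cdot\,,\,t<\mathfrak T]$ with respect to $\nu$. By reversibility and the maximum principle,
\begin{equation}\label{eq:dens}
f_t\le e^{CH/n},\qquad\nu[f_0^2]\le e^{CH/n},\qquad\PP[\xi_t\in\cdot\,,\,t<\mathfrak T]\le e^{2C_*H}\nu_0.
\end{equation}
In particular $e^{-CH/n}f_t$ is admissible. Moreover, for every function $\psi$,
\begin{equation}\label{eq:der}
\frac d{dt}\nu[f_t^2e^{2\psi}]=-2\cE(f_t,f_te^{2\psi}).
\end{equation}

\emph{The interface does not move too far.} Let $\phi_I$ be the average of $\phi$ on $I$, where $|I|\ge\ell$. Let $z>0$ satisfy $z^2|I|/T=O(H)$, and take
\[
\psi=\lambda\min\{z,(|Y_I-\phi_I|-D)_+\},\qquad\lambda=cz|I|/T,
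\]
with $c$ small. This function vanishes on the support of $f_0$. By \eqref{eq:der}, Lemma~\ref{lem:davies} and Gr\"onwall's lemma, $\nu[f_t^2e^{2\psi}]\le2\exp(CH/n+C\lambda^2T/|I|)$ for $t\le T$. Since $\nu[hM\le C_*H]\le Ne^{C_*H}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:gauss}
\PP\big[t<\mathfrak T,\ |Y_I(\xi_t)-\phi_I|\ge D+z\big]\le\exp\big(C_*H-cz^2|I|/T\big).
\end{equation}

Take $I=[-N,N]$ and $z=C_*D/5$, so that $z^2|I|/T=2C_*^2H/25$. If $C_*\ge50$, a typical configuration with $hM\ge C_*H-1$ satisfies $|Y-\phi_I|\ge D+z$. We fix $C_*$, in terms of $\beta$ only, so large that \eqref{eq:gauss} is at most $e^{-2H}$. Atypical configurations are controlled by \eqref{eq:dens}. Thus
\[
\PP[\mathfrak T\le T]\le|\Sigma|\int_0^T\PP[t<\mathfrak T,\ hM(\xi_t)\ge C_*H-1]\,dt\le e^{-H}.
\]

Next, take $|I|=\ell$ and $z=Cn^5D$. Then $z^2|I|/T=C^2H$, and \eqref{eq:gauss} is at most $e^{-2H}$ for $C$ large.

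To pass from mean heights to heights, we use \eqref{eq:visit}. For $z\le w$, the interface has two vertices at horizontal distance at most $w$ and with height difference at least $z$ only on a set of $\nu_0$-mass
\begin{equation}\label{eq:osc}
\text{at most }N^Ce^{-cz^2/w}.
\end{equation}
Take $w=2\ell$ and $z=Cn^5D$, and use \eqref{eq:dens}. With probability at least $1-e^{-cH}$, every $\xi_{[j]}$ with $j\le J$ then extends to a typical configuration whose interface satisfies $|\hy-\phi|\le Cn^5D$ in the region $|x_1|\le N+2\rho$. Now (i) follows from (T3).

\emph{The interface does move.} Proposition~\ref{prop:hardy} and \eqref{eq:der} with $\psi=0$ give
\[
\nu[f_T^2]\le e^{CH/n-ch^2NT}+\negl\le e^{-cH},
\]
provided that $n$ is large. For a small enough $c_1=c_1(\beta)$, we deduce
\[
\PP[T<\mathfrak T,\ hM(\xi_T)\le20c_1H]\le\big(\nu[f_T^2]\,Ne^{20c_1H}\big)^{1/2}\le e^{-cH}.
\]
A typical configuration with $hM>20c_1H$ has $Y\ge4c_1D$. Its interface thus reaches height $3c_1D$ somewhere in $|x_1|\le N$.

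Apply \eqref{eq:osc} with $w=\ell/n^{11}$ and $z=c_1D$. Here $z^2/w=c_1^2nH$, which beats the factor in \eqref{eq:dens} for $n$ large. Hence, with probability at least $1-e^{-cH}$, the interface at time $T$ stays above height $2c_1D$ over some interval of length $2w$ centred in $[-N,N]$. Placing test sites with horizontal spacing about $w/2$, we obtain (iii) from (T3).\qed

\section{Analysis of the dynamics in the plane}\label{sec:plane}

We now fix $n$ large, and set
\[
R=n^{22}/h,\qquad D'=n^6D/10,\qquad g=c_1D/4.
\]
Note that $N^2/R=D/n^2$.

\subsection{Evolution of a disc}

\begin{Prop}\label{prop:disc}
Uniformly in $z\in\R^2$, the following holds with probability $1-O(h^\infty)$.
\begin{enumerate}
\item[(i)] The process started from $\pm$ on $\DD(z,R)$ and $\mp$ elsewhere is $\pm$-saturated on $\DD(z,R-D')$ at steps $1,\dots,J+1$.
\item[(ii)] The process $\sigma^{\DD(z,2R)}$ is $+$-saturated on $\DD(z,2R-D')$ at steps $1,\dots,J+1$, and on $\DD(z,2R+g)$ at step $J+1$.
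\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Proof of (i).} We begin with $\sigma=\sigma^{\DD(z,R)}$. Write $d(x)=|x-z|-R$, and choose $O(R)$ points on the circle with spacing at most one. Near each of them, place a copy of $\Sigma$ and of $\xi$, with profile $\phi=-\chi$. Using a lattice symmetry and a translation, we arrange that the plus side faces the disc, and that the line $\hy=0$ is parallel to the tangent, at depth $4D/n+O(1)$. In the coordinates of each copy,
\begin{equation}\label{eq:geom}
\big|d(x)-(1+b^2)^{-1/2}\hy(x)+4D/n\big|\le CN^2/R+C\le D/n\qquad(x\in\Sigma).
\end{equation}
All copies use the common clocks and marks, and their initial states are independent of these.

By Proposition~\ref{prop:bar} and Lemma~\ref{lem:sat}, the following holds with probability at least $1-e^{-cH}$, for all sites of $\DD(z,2R)$ and all steps up to $J+1$:
\begin{itemize}
\item every copy satisfies the conclusions of Proposition~\ref{prop:bar};
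\item every site is screened, and $\Phi_j(\zeta^+_{j-1})(x)=\zeta_j^+(x)$ for $j\ge2$;
\item in every copy, each stable site of $\Sigma^\circ$ is saturated at the next step.
\end{itemize}
On this event, we prove by induction on $1\le j\le J+1$ that
\begin{enumerate}
\item[$(\mathrm A_j)$] $\sigma$ is $+$-saturated at step $j$ on $\{d\le-D'\}$;
\item[$(\mathrm B_j)$] $\sigma_{[j]}\ge\xi_{[j]}$ on $\Sigma^\circ$, for every copy.
\end{enumerate}

By screening, $\sigma$ is $+$-saturated at step $1$ on $\{d\le-2\rho\}$. This gives $(\mathrm A_1)$. By \eqref{eq:geom}, the other sites of $\Sigma^\circ$ have height at least $2D/n$, so $\xi$ is $-$-saturated there. Now \eqref{eq:order} gives $(\mathrm B_1)$.

Assume both statements at step $j-1$. If $d(x)\le-D'-2\rho$, then
\[
\sigma_{[j]}(x)=\Phi_j(\zeta_{j-1}^+)(x)=\zeta_j^+(x).
\]
If $-D'-2\rho<d(x)\le-D'$, consider the copy nearest to $x$. In it, $\phi(x_1)=0$ and $\hy(x)\le-C_1n^5D$. Hence $\xi$ is $+$-saturated at $(x,j)$, and so is $\sigma$ by $(\mathrm B_{j-1})$. This proves $(\mathrm A_j)$.

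Monotonicity gives $(\mathrm B_j)$ at the sites with $B_\rho(x)\subset\Sigma^\circ$, and $(\mathrm A_j)$ gives it where $d(x)\le-D'$. Any remaining site is close to the top or to a lateral side of $\Sigma^\circ$. In the second case, $\hy(x)\ge-2D'$ and $\phi(x_1)\le-5D'$. In both cases $\hy(x)-\phi(x_1)\ge C_1n^5D$, so $\xi$ is $-$-saturated at $(x,j)$. This proves $(\mathrm B_j)$.

The induction used only items (i) and (ii) of Proposition~\ref{prop:bar}, which hold for both profiles. For a minus disc, we repeat it with $\phi=\chi$ and with the two signs exchanged.

\emph{Proof of (ii).} The first claim follows from (i), applied to discs of radius $R$ inside $\DD(z,2R)$.

For the second claim, fix a unit vector $e$, and include $z+Re$ among the points chosen above. By $(\mathrm B_J)$ and Proposition~\ref{prop:bar}(iii), the probability that no test site of this copy is $+$-stable in $\sigma_T^{\DD(z,R)}$ is at most $e^{-cH}$. This event is an intersection of at most $Cn^{21}$ decreasing events. By Harris' theorem~\cite[Theorem~II.2.14]{Lig}, the law of $\sigma_T^{\DD(z,R)}$ has positive correlations. Hence some deterministic test site $z+w_e$ fails to be $+$-stable with probability at most $e^{-cH/n^{21}}=O(h^\infty)$. It is then $+$-saturated at step $J+1$ with probability $1-O(h^\infty)$. By construction,
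\[
R+2g\le w_e\cdot e\le R+D,\qquad|w_e\cdot e^\perp|\le2N.
\]

Let $x=z+re$ be a site with $R\le r\le2R+g$. Then
\[
|x-w_e-z|^2\le(R-g)^2+4N^2\le R^2,
\]
so that $\DD(x-w_e,R)\subset\DD(z,2R)$. By invariance under lattice translations and monotonicity, $\sigma^{\DD(z,2R)}$ is $+$-saturated at $(x,J+1)$ with probability $1-O(h^\infty)$. A union bound concludes the proof.
\end{proof}

For $i\ge0$, let $\mathcal O(z,i)$ be the following event. The conclusions of Proposition~\ref{prop:disc} hold for the processes started at time $iT$, and all sites of $\DD(z,h^{-2})$ are screened during the next $J+2$ steps. Its probability is $1-O(h^\infty)$. Since $\rho J\ll h^{-2}$, it depends only on the rings in $\DD(z,2h^{-2})$ during these steps. On $\mathcal O(z,i)$, every process $\sigma$ has the following two properties.
\begin{enumerate}
\item[$(+)$] If $\sigma$ is $+$-saturated on $\DD(z,2R+g/2)$ at step $iJ+1$, then it is $+$-saturated on $\DD(z,2R+g)$ at step $(i+1)J+1$, and on $\DD(z,2R-D')$ at all steps in between.
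\item[$(-)$] If $\sigma$ is $-$-saturated on $\DD(z,R+2\rho)$ at step $iJ+1$, then it is $-$-saturated on $\DD(z,R-D')$ until step $(i+1)J+1$.
\end{enumerate}
To see $(+)$, consider the process started from $\DD(z,2R)$ at time $iT$. At step $iJ+1$, it is $-$-saturated at all screened sites outside $\DD(z,2R+2\rho)$. By \eqref{eq:order}, it then lies below $\sigma$ on $\DD(z,h^{-2})$. By screening, the order persists on $\DD(z,3R)$ for $J$ further steps. The proof of $(-)$ is the same.

Finally, suppose that $\sigma$ is $\pm$-saturated on $B_\rho(x)$ at step $j$. Then it agrees there with $\sigma^\pm_{[j]}$, which lies between $\sigma_{[j]}$ and $\zeta_j^\pm$. If $x$ is screened in the next step, then $\sigma_t(x)=\sigma_t^\pm(x)$ throughout that step. In both theorems, it therefore suffices to prove saturation on $B_\rho(x)$ at the last step completed by time $t$. Note that their assumption on $t$ implies $t/T\to\infty$.

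\subsection{Upper bound: proof of Theorem~\ref{th:up}}

By monotonicity, we may assume that $U=\{y:y\cdot e\le0\}$ is a half-plane. Let $m=\lceil t/T\rceil$. Since $t\le h^{-K}$, with probability $1-O(h^\infty)$ the events $\mathcal O(z,i)$ hold for all $i\le m$ and all $z\in\Z^2\cap\DD(x,10Rm)$.

At step $1$, the process $\sigma^U$ is $-$-saturated on $\{y\cdot e\ge2\rho\}\cap\DD(x,10Rm)$. By $(-)$ and induction on $i\le m$, it is $-$-saturated on
\[
\{y:y\cdot e\ge2\rho+2D'i\}\cap\DD(x,10Rm-3Ri)
\]
at all steps up to $iJ+1$. Since $2D'm\le n^6ht$, this set contains $B_\rho(x)$ for $i=m$, as soon as $x\cdot e\ge2n^6ht$.\qed

\subsection{Lower bound: proof of Theorem~\ref{th:low}}

Take $C=3n^{22}$. There is a point $z_0$ such that $\DD(z_0,2R+g)\subset U$ and $|x-z_0|\le2R+2g+cht$. A \emph{chain} is a sequence $(z_i)_{0\le i\le t/T}$ in $z_0+\Z^2$ such that $|z_{i+1}-z_i|\le g/2$ and $\mathcal O(z_i,i)$ holds for every $i$. By $(+)$, the saturated disc follows any chain. It suffices to find a chain whose last two points lie within distance $2R-2D'$ of $x$.

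Suppose first that $t\le h^{-6}$. Let the points $z_i$ move along an approximately straight line towards $x$, by at least $g/3$ each time, and stop once they are close enough. Since $g/T=c_1h/4$ and $t/T\to\infty$, they arrive in time if $c$ is small. By a union bound, they form a chain with probability $1-O(h^\infty)$.

For $t>h^{-6}$, let $\mathsf W=\lceil h^{-3}\rceil$ and $\mathsf I=\lceil20\mathsf W/g\rceil$. Declare $(y,m)\in\Z^2\times\Z_{\ge0}$ \emph{open} if $\mathcal O(z_0+z,i)$ holds for all $z\in\Z^2\cap B_{2\mathsf W}(\mathsf Wy)$ and all $m\mathsf I\le i\le(m+2)\mathsf I$. This percolation has a range of dependence bounded independently of $h$. A point is closed with probability at most $p=O(h^\infty)$.

Let $y$ be a lattice point nearest to $(x-z_0)/\mathsf W$, and let $m=\lfloor t/(\mathsf IT)\rfloor-1$. If $c$ is small, then $|y|_1\le m/10$. Any open oriented path from $(0,0)$ to $(y,m)$, with spatial steps of length at most one, yields a suitable chain. Restrict the spatial coordinate to a fixed bi-infinite geodesic of $\Z^2$ through $0$ and $y$. The standard contour argument for planar oriented percolation with finite range of dependence~\cite[Section~10]{Dur} shows that such a path exists with probability at least $1-Cp^c$, uniformly in $m$. Since $Cp^c=O(h^\infty)$, the theorem follows.\qed

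\appendix
\section{Proof of Lemma~\ref{lem:local}}

We may assume that $R$ is large. By symmetry, we may also assume that $V\subset B_R(0)$ and that the line is $\{\lambda=0\}$, where $\lambda(x)=x_2-bx_1-b'$ and $|b|\le1$. Set $w=R^{3/4}$ and $V_y=V\cap\{\lambda<y\}$.

\emph{Influence of the boundary.} Let $y\le-w$, and let $\eta$ equal $s$ outside $V$. We claim that the marginals of $\mu^\eta_{V_y}$ and $\mu^s_{V_y}$ on $V_{y-4w}$ are within $\varepsilon_R=R^Ce^{-c\sqrt R}$ in total variation.

Since $V_y$ contains no defect, multiplication by $s$ reduces the claim to the case $s\equiv+$. We may assume that $V_y\ne V$. By the cluster coupling, it suffices to bound the $\mu_{V_y}^\eta$-probability that a minus path joins $\{\lambda\ge y\}$ to $V_{y-4w}$. By FKG, this probability increases if we replace $V_y$ by the parallelogram
\[
\{x\in\V:|x_1|\le R,\ y-10R\le\lambda(x)<y\},
\]
with boundary condition $-$ on $\{\lambda\ge y-2w\}$ and $+$ elsewhere. There, such a minus path forces the interface to reach $\{\lambda\le y-3w\}$. By \eqref{eq:sur} and \eqref{eq:visit}, this has probability at most $R^Ce^{-cw^2/R}$, which proves the claim.

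\emph{A sweep of block updates.} Let $\pi=\mu^s_{V_{-w}}$. By the claim, every $\mu^\eta_{V_y}$ is within $2\varepsilon_R$ of $\pi$ on $V_{y-4w}$. Starting from an arbitrary configuration $\eta$, resample the non-empty blocks $V_y\setminus V_{y-5w}$, for $y=\dots,-2w,-w$ in increasing order.

Suppose that, just before the block $y$ is resampled, the law on $V_{y-5w}$ is within $\delta$ of $\pi$. It is then within $\delta+2\varepsilon_R$ of the marginal of $\mu^\eta_{V_y}$, and the spins outside $V_y$ have not been touched. After the update, the law on $V_{y-4w}$ is therefore within $\delta+4\varepsilon_R$ of $\pi$. At the end, the law on $V_{-5w}$ is within $CR\varepsilon_R$ of $\pi$.

Perform the symmetric sweep on the other side of the line, which is independent of the first. Then resample $V\cap\{|\lambda|\le5w\}$. The final law depends on $\eta$ only through an error $CR\varepsilon_R=o(1)$ in total variation.

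\emph{Conclusion.} Write $\mu=\mu_V^s$. Let $P_B$ be the operator that resamples a block $B$, and let $P$ be the product of these operators along the whole sweep. The operator $P-\mu$ has norm $o(1)$ on $L^\infty(\mu)$, and norm at most $2$ on $L^1(\mu)$. By interpolation, its norm on $L^2(\mu)$ is at most $1/2$. Hence
\[
\|f-\mu[f]\|_2\le2\|f-Pf\|_2\le2\sum_B\|f-P_Bf\|_2.
\]
Each block has at most $Cw$ sites in each column. The cut-width bound on the spectral gap~\cite{Mar,BKMP}, which holds for every boundary condition, gives
\[
\|f-P_Bf\|_2^2\le R^Ce^{Cw}\sum_{x\in B}\mu[(\nabla_xf)^2].
\]
There are at most $CR$ blocks, and the lemma follows.\qed

\end{document}
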